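\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\hS}{\widehat{\mathcal S}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\sL}{\mathscr L}
\newcommand{\sS}{\mathscr S}
\newcommand{\sC}{\mathscr C}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{The Paley--Wiener space of a $p$-adic symmetric space}
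\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric space of a reductive $p$-adic group or, more generally, a spherical variety of the class studied by Delorme, Harinck and Sakellaridis. We determine the image of the space of test functions on $X$ under the Fourier transform of $L^2(X)$. It has a canonical filtration whose graded pieces consist of all scattering-invariant rational sections with no pole in the closed positive chamber. As a result, the image is cut out by conditions in codimension one. Dually, we classify the eigenfunctions on $X$ by their leading terms at infinity. For a pair of tempered symmetric spaces we deduce a trace Paley--Wiener theorem, and show that every invariant distribution on their product is a weak limit of linear combinations of tempered relative characters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

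Our aim is to decide which functions on the unitary spectrum of a $p$-adic symmetric space are Fourier transforms of compactly supported functions, and to apply the answer to eigenfunctions and to invariant distributions. We work under the hypotheses of Delorme, Harinck and Sakellaridis \cite{DHS}, which hold for all symmetric spaces and for some other spherical varieties (\S\ref{ss:assumptions}). Their Paley--Wiener theorem for the Harish-Chandra Schwartz space is our main input.

Let $X$ be such a space for a reductive group $G$. Let $\cS(X)=C_c^\infty(X)$, and let $\sC(X)$ be the Harish-Chandra Schwartz space. Each subset $\Theta$ of the set $\Delta_X$ of simple spherical roots gives a boundary degeneration $X_\Theta$, parabolically induced from a variety $X_\Theta^L$ for a Levi subgroup $L_\Theta$. We write $W_X$ for the little Weyl group. All function spaces are tacitly replaced by their invariants under a small compact open subgroup $J$, and $\fz$ is the center of the Hecke algebra of level $J$.

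\subsection{Paley--Wiener for the Schwartz space}

The representations $\sigma$ of $L_\Theta$ which occur in $L^2(X^L_\Theta)$ discretely modulo the center form torsors $Y$ under compact tori. We call these the \emph{families} of $X_\Theta$; finitely many of them matter at level $J$. The complexification $Y_\CC$ carries a vector bundle $\sL$, whose fiber at $\sigma$ is a multiple of the representation induced from $\sigma$. The normalized constant terms attach to $f\in\cS(X)$ a rational section $\cF_Yf$ of $\sL$. The collection $\cF f=(\cF_Yf)_Y$ is the \emph{Fourier transform} of $f$. It is invariant under certain rational operators $\sS_w$, $w\in W_X$, called scattering operators.

In \cite{DHS} it is proved that $\cF$ identifies $\sC(X)$ with the invariant smooth sections over the unitary spectrum. The result there for $\cS(X)$ uses cuspidal spectra. It identifies $\cS(X)$ with the invariants in a module of rational sections which is given by generators and is otherwise left undetermined, so it provides no test for membership. When $X$ is a group this is the first half of the theorem of Bernstein \cite{Be} and Heiermann \cite{He}, whose statement does not carry over to other spaces \cite[\S16]{DHS}. We supply a test, using discrete spectra in place of cuspidal ones.

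A point $\sigma\in Y_\CC$ has a \emph{height} $h(\sigma)$, which records the growth on $X_\Theta$ of the corresponding eigenfunctions. It lies in a Euclidean space $V$ on which $W_X$ acts, and it vanishes when $\sigma$ is unitary. We call $\sigma$ \emph{positive} if $h(\sigma)$ lies in the closed positive chamber $V^+$. Let $a(Y)$ be the squared length of the real part of the cuspidal support of a unitary member of $Y$. For a real number $a$, put
\[
\cS(X)_a=\{f\in\cS(X): \cF_Yf=0\text{ whenever }a(Y)>a\},
\]
and let $\cS(X)_{<a}$ be defined by the same vanishing for $a(Y)\ge a$. This is a finite filtration, running from $0$ to $\cS(X)$. Let $\Lambda_a(X)$ be the space of \emph{all} invariant collections $(F_Y)_{a(Y)=a}$ of rational sections which are regular at every positive point.

\begin{theorem}[cf.\ Theorem \ref{t:graded}]\label{t:A}
For every $a$, the Fourier transform induces an isomorphism
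\[
\cS(X)_a/\cS(X)_{<a}\xrightarrow{\ \sim\ }\Lambda_a(X).
\]
\end{theorem}

The right hand side involves only the data of the Plancherel formula. No information about the poles of the scattering operators, or of the Eisenstein integrals, enters its definition. The theorem leads to a description of the whole image.

\begin{theorem}[cf.\ \S\ref{ss:proofB}]\label{t:B}
Let $Y$ be a family, and $D\subset Y_\CC$ a prime divisor containing a positive point. For $f\in\cS(X)$, the principal part of $\cF_Yf$ along $D$ is a linear function $r_D$ of the sections $\cF_{Y'}f$ with $a(Y')>a(Y)$. It depends only on a finite jet of these sections along the locus where their cuspidal supports are those of points of $D$, and $r_D=0$ for all but finitely many $D$.

An invariant collection $(F_Y)_Y$ of rational sections is the Fourier transform of a test function if and only if, for all such $Y$ and $D$,
\begin{equation}\label{e:residue}
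\text{the principal part of $F_Y$ along $D$ equals } r_D\big((F_{Y'})_{a(Y')>a(Y)}\big).
\end{equation}
\end{theorem}

The conditions are to be read in order of decreasing $a(Y)$; those already imposed guarantee that the next $r_D$ is defined. They express residues of Eisenstein integrals in terms of other Eisenstein integrals, and so are relations of Arthur--Campoli type. The real Paley--Wiener theorems of Arthur \cite{Ar} and of van den Ban and Schlichtkrull \cite{BS} impose all such relations, at all points. Here only those along divisors on the positive side are needed. A Paley--Wiener property of a different, categorical, kind has been proved for a larger class of spaces by Yom Din \cite{YD}.

\subsection{Eigenfunctions}

Let $\cA(X)$ be the space of $\fz$-finite functions on $X$. The exponents of their asymptotics define subspaces $\cA(X)_{\le t}$ and $\cA(X)_{<t}$ of functions of exponential growth rate at most $t$, or less than $t$ (\S\ref{ss:eigen}). The tempered functions are those of $\cA(X)_{\le0}$. Each $\lambda\in V^+$ lies in the open face indexed by some $\Omega\subset\Delta_X$. Let $\cA_\lambda$ be the space of functions on $X_\Omega$ obtained by inducing the tempered eigenfunctions on $X_\Omega^L$, multiplied by the character $e^\lambda$.

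\begin{theorem}[cf.\ \S\ref{ss:eigen}]\label{t:C}
Taking leading terms at infinity gives isomorphisms
\[
\cA(X)_{\le t}/\cA(X)_{<t}\xrightarrow{\ \sim\ }\bigoplus_{\lambda\in V^+,\ |\lambda|=t}\cA_\lambda .
\]
\end{theorem}

This is the analog of Franke's filtration of the space of automorphic forms \cite{Fr}. For real symmetric spaces, filtrations of this kind are due to Souaifi \cite{So} and to Delorme and Souaifi \cite{DS}. For $p$-adic groups, filtering by the size of the cuspidal support is a familiar device (see \cite{Sol}), and regularity on the positive chamber appears in Braverman and Kazhdan's definition of the asymptotic Hecke algebra \cite{BK}. We have borrowed these ideas.

\subsection{Invariant distributions}

Call a symmetric space $X$ \emph{tempered} if $L^2(X)$ is a tempered representation of $G$. Examples are groups, Galois pairs, $\GL_n\times\GL_n\backslash\GL_{2n}$, and spaces of nondegenerate quadratic or hermitian forms. Let $X,X'$ be two such spaces for the same group. The test objects of the relative trace formula for this pair are the coinvariants
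\[
\cI=\cS(X\times X')_G=\cS(X)\otimes_G\cS(X').
\]
Let $\cI_a$ be the image in $\cI$ of $\cS(X)_a\otimes\cS(X')_a$, and define $\cI_{<a}$ similarly. A \emph{tempered relative character} is a distribution $f\otimes f'\mapsto\langle\ell f,\ell'f'\rangle$, where $\pi$ is a tempered representation of finite length and $\ell:\sC(X)\to\pi$, $\ell':\sC(X')\to\tilde\pi$ are continuous morphisms.

\begin{theorem}[cf.\ \S\ref{ss:proofD}]\label{t:D}
Let $X$ and $X'$ be tempered symmetric spaces.
\begin{enumerate}
\item For every $a$ we have $\cI_a/\cI_{<a}\simeq\Lambda_a(X)\otimes_G\Lambda_a(X')$.
\item The tempered relative characters span a weakly dense subspace of the space of $G$-invariant distributions on $X\times X'$.
\end{enumerate}
\end{theorem}

The two parts are relative counterparts of the trace Paley--Wiener theorem of Bernstein, Deligne and Kazhdan \cite{BDK} and of Kazhdan's density theorem \cite{Ka}. Formula \eqref{e:Dlocal} makes the tensor product in (1) explicit in terms of tempered data on Levi varieties. The closest earlier result known to us is due to Coutens \cite{Co}, who proves a trace Paley--Wiener theorem for relative Bessel distributions on one series of spaces, $\GL_n(F)\backslash\GL_n(E)$. Her description is ungraded, hence more precise than (1) in form.

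We do not compute the scattering operators or the maps $r_D$ in terms of $L$-functions. Nor do we reach non-factorizable varieties: for these Theorem \ref{t:A} can fail, as we show in \S\ref{ss:tree}.

\subsection{Proofs}

All the modules involved are finitely generated over $\fz$, so we may complete at a maximal ideal $\fm$. In Section \ref{s:tempered} we restate the theorem of \cite{DHS} on $\sC(X)$ as a description of one quotient of the completed Schwartz space. Twisting by characters, we obtain such a quotient for each $X_\Omega$ and each positive exponent $\lambda$. Section \ref{s:leading} contains the key computation. A test function that comes from $X_\Omega$ with exponent $\lambda$ has vanishing Fourier transform at heights shorter than $\lambda$, and at height $\lambda$ its transform can be read off on $X_\Omega$. Over a fixed $\fm$, the quantity $a(Y)+|h(\sigma)|^2$ is constant. This turns the local filtration by growth into the global filtration by $a$, and Theorems \ref{t:A}--\ref{t:C} follow in Section \ref{s:schwartz}. In Section \ref{s:distributions} we use the orthogonality of standard modules, and a deformation to the unitary spectrum, to prove Theorem \ref{t:D}.

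\part{Structure, notation and preliminaries}

\section{Boundary degenerations, exponents and the Fourier transform}

\subsection{Assumptions}\label{ss:assumptions}

The base field is non-Archimedean local of characteristic zero, and a variety is denoted by the same letter as its set of points. The group $G$ is connected reductive. We assume that $X$ and its Levi varieties satisfy the hypotheses of \cite[\S2.1]{DHS}, as all symmetric spaces do. Group actions on functions are normalized to be unitary on $L^2$, and $C^\infty(X)$ is identified with the smooth dual of $\cS(X)$.

We have $\cS(X_\Omega)=I_{\Omega^-}\cS(X^L_\Omega)$, where $I_{\Omega^-}$ is normalized induction from a parabolic subgroup $P_\Omega^-$ with Levi quotient $L_\Omega$. The boundary degenerations of $X_\Omega$ are the $X_\Xi$ with $\Xi\subset\Omega$. Its little Weyl group is the subgroup $W_\Omega\subset W_X$ generated by the reflections in $\Omega$. A superscript $\Omega$ marks maps attached to $X_\Omega$; they are induced from the corresponding maps for $X_\Omega^L$. The split center of $L_\Omega$ acts on $X_\Omega$ by $G$-automorphisms, and we call its image $A_\Omega$. We put
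\[
W_X(\Theta,\Xi)=\{w\in W_X: w\Xi=\Theta\},\qquad
c_\Omega(\Xi)=\#\{w\in W_\Omega:w\Xi\subset\Omega\}.
\]

\subsection{Chambers}

Let $\mathfrak a_0^*$ be the real span of the characters of a maximal split torus of $G$. Fix an inner product on it, invariant under the Weyl group $W$ of $G$. A character of the split center of a standard Levi subgroup $L$ has a real part in $\mathfrak a_L^*\subset\mathfrak a_0^*$. Restriction to the center of a larger Levi subgroup corresponds to orthogonal projection.

Let $V_\Theta\subset\mathfrak a_{L_\Theta}^*$ be the space of real parts of characters of $A_\Theta$, and $p_\Theta$ the orthogonal projection onto it. The reflection group $W_X$ acts on $V=V_\emptyset$, and $V_\Theta$ is the fixed space of $W_\Theta$. Each $b\in A_\Theta$ defines $H(b)\in V_\Theta$ by $|\chi(b)|=e^{\langle\operatorname{Re}\chi,H(b)\rangle}$. There is a closed Weyl chamber $V^+$ whose face $V_\Theta^+=V^+\cap V_\Theta$ is spanned by the $H(b)$, for $b$ in the monoid which moves points of $X_\Theta$ towards infinity. Let $V_\Theta^{++}$ be the interior of this face in $V_\Theta$.

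The assumption that the Levi varieties are factorizable is used as follows. Each $\lambda\in V_\Omega\otimes\CC$ defines an unramified character $e^\lambda$ of $L_\Omega$, and a nowhere vanishing function on $X_\Omega^L$ transforming by it. Multiplication by this function is an automorphism of $\cS(X_\Omega^L)$ that twists the group action, and it is compatible with asymptotics and with the Fourier transform.

For $\mu\in V_\Xi$, let $\mu^+$ be the point of $V_\Xi^+$ nearest to $\mu$. We need a form of Langlands' combinatorial lemma.

\begin{lemma}\label{l:langlands}
Let $\Xi\subset\Omega$ and $\mu\in V_\Xi$.
\begin{enumerate}
\item If $\mu^+\in V_\Omega^{++}$, then $\mu^+=p_\Omega\mu$.
\item If $\lambda=p_\Omega\mu$ lies in $V^+$, and $\langle\mu-\lambda,H\rangle>0$ for some $H\in V_\Xi^+$, then $|\mu^+|>|\lambda|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $V_\Omega^{++}$ is open in $V_\Omega$. In (2), both $\lambda$ and $\mu^+$ are orthogonal projections of $\mu$ to subspaces, so
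$|\mu^+|^2-|\lambda|^2=|\mu-\lambda|^2-|\mu-\mu^+|^2$.
This is positive, because for small $\epsilon>0$ the point $\lambda+\epsilon H\in V_\Xi^+$ is closer to $\mu$ than $\lambda$ is.
\end{proof}

\subsection{Results used from \cite{DHS}}\label{ss:facts}

We choose $J$ so that the representations generated by their $J$-fixed vectors form a finite union of Bernstein components. Such subgroups form a basis of neighborhoods of $1$ \cite{BD}. The algebra $\fz$ is then finitely generated, and the Hecke algebra is finite over it. The following statements hold for $X$, and likewise for the $X_\Omega$ and $X_\Omega^L$.

\smallskip
\noindent(A) \emph{Asymptotics} \cite[\S2 and \S7]{DHS}, after \cite{SV,AAG}. Each $\cS(X_\Xi)$ is a finitely generated $\fz$-module. There are $G\times A_\Omega$-equivariant maps $e_\Xi^\Omega:\cS(X_\Xi)\to\cS(X_\Omega)$, transitive in $\Xi\subset\Omega$. Writing $e_\Xi=e_\Xi^{\Delta_X}$, any $\phi\in C^\infty(X)$ agrees with $e_\Xi^*\phi$ near $\Xi$-infinity. Hence a $\fz$-finite $\phi$ is tempered, that is, continuous on $\sC(X)$, if and only if for every $\Xi$ the real parts $\mu$ of the $A_\Xi$-exponents of $e_\Xi^*\phi$ satisfy $\langle\mu,H\rangle\le0$ for all $H\in V_\Xi^+$.

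\smallskip
\noindent(B) \emph{The Fourier transform} \cite[Theorems 1.4 and 9.3, Proposition 8.5]{DHS}. The maps $\cF_Y$ and $\sS_w:\sL_\sigma\to\sL_{w\sigma}$ are rational in $\sigma$, regular on the unitary set, and $G$-equivariant. One has $\sS_{w'}\sS_w=\sS_{w'w}$. The map $\cF$ extends to a topological isomorphism from $\sC(X)$ onto the invariant collections of smooth sections over the unitary families.

\smallskip
\noindent(C) \emph{Bernstein maps} \cite[Theorems 1.2, 9.1 and 9.3]{DHS}. There are transitive maps $\iota^\Omega_\Xi:L^2(X_\Xi)\to L^2(X_\Omega)$. The sum $\cF_\Theta$ of the $\cF_Y$ over the families of $X_\Theta$ is the spectral form of $\iota^*_{\Theta,\disc}$, the adjoint of $\iota_\Theta$ followed by projection to the discrete part. Let $S_w$ be the operator on discrete parts given fiberwise by $\sS_w$. On $L^2(X_\Xi)_\disc$,
\[
\iota^*_{\Theta,\disc}\,\iota_\Xi=\sum_{w\in W_X(\Theta,\Xi)}S_w,\qquad \iota_\Theta S_w=\iota_\Xi .
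\]
On $L^2(X_\Omega)$ one has $\sum_{\Xi\subset\Omega}c_\Omega(\Xi)^{-1}\iota^\Omega_\Xi\,\iota^{\Omega*}_{\Xi,\disc}=1$.

\smallskip
For $\sigma$ in a complexified family of $X_\Theta$, the \emph{height} $h(\sigma)\in V_\Theta$ is the real part of the $A_\Theta$-exponent of the functions on $X_\Theta$ which factor through $\sL_\sigma$. It is minus the real part of the central character of $\sigma$, and $h(w\sigma)=wh(\sigma)$.

\smallskip
\noindent(D) \emph{Exponents} \cite[Propositions 10.1 and 11.1, Corollary 10.3, formula (11.1)]{DHS}. Let $Y$ be a family and $\Omega$ arbitrary. Over a finite \'etale cover of $Y_\CC$ one has $\cF_Y\circ e_\Omega=\sum_iB_i$, a finite sum of rational families of $G$-morphisms $\cS(X_\Omega)\to\sL_\sigma$. Each $B_i$ is a generalized eigenvector of $A_\Omega$, for a character depending regularly on $\sigma$. The corresponding exponent of functions on $X_\Omega$ has real part
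\begin{equation}\label{e:exponents}
\mu_i+p_\Omega(w_ih(\sigma)),\qquad w_i\in W,
\end{equation}
where either $\mu_i=0$, or $\langle\mu_i,H\rangle<0$ for all $H\in V_\Omega^{++}$. On the unitary set, the sum of the $B_i$ with $\mu_i=0$ is $\cF_Y\circ\iota_\Omega$.

\subsection{Completions}\label{ss:completions}

A maximal ideal $\fm\subset\fz$ corresponds to a cuspidal support. Let $|\fm|$ be the length of its real part. The action of $\fz$ on $\sL$ defines a finite morphism $Y_\CC\to\operatorname{Spec}\fz$. For unitary $\sigma\in Y$, the real part of the cuspidal support is orthogonal to $\mathfrak a^*_{L_\Theta}$. Therefore
\begin{equation}\label{e:pythagoras}
|\fm|^2=a(Y)+|h(\sigma)|^2\qquad\text{if $\sigma\in Y_\CC$ lies over $\fm$.}
\end{equation}
Scattering preserves cuspidal supports, hence $a(Y)$.

A hat denotes completion at $\fm$. Let $\widehat{\mathcal O}_\sigma$ be the completed local ring of $Y_\CC$ at $\sigma$, and $\widehat\sL_\sigma$ the free $\widehat{\mathcal O}_\sigma$-module of formal sections of $\sL$. If $R$ is a finitely generated $\fz$-module of rational sections, then $\widehat R$ embeds in the sum, over the points $\sigma$ above $\fm$, of the spaces $\widehat\sL_\sigma\otimes\operatorname{Frac}\widehat{\mathcal O}_\sigma$. We call the components of an element of $\widehat R$ its \emph{germs}.

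The functions on $X_\Xi$ killed by a power of $\fm$ form the Matlis dual of $\hS(X_\Xi)$. Since $A_\Xi$ acts on the latter through a finite $\widehat\fz$-algebra, there is a finite decomposition
\[
\hS(X_\Xi)=\bigoplus_{\mu\in V_\Xi}\hS(X_\Xi)_\mu ,
\]
in which the summand of index $\mu$ is dual to the functions whose exponents have real part $\mu$. The map $e^\Omega_\Xi$ sends it into $\hS(X_\Omega)_{p_\Omega\mu}$.

\part{Eisenstein integrals}

\section{The tempered quotient}\label{s:tempered}

Fix $\fm$ in this section and the next. Let $\lambda\in V_\Omega^{++}$; note that $\lambda$ determines $\Omega$. We first compare the scattering operators of $X_\Omega$ and $X$.

\begin{lemma}\label{l:compatible}
For $\Theta,\Xi\subset\Omega$ and $w\in W_\Omega$ with $w\Xi=\Theta$, we have $\sS_w^\Omega=\sS_w$.
\end{lemma}

\begin{proof}
We have $\iota_\Theta^\Omega S_w^\Omega=\iota_\Xi^\Omega$. Applying $\iota^*_{\Theta,\disc}\iota_\Omega$ and using (C) gives
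\[
\sum_{v\in W_X(\Theta,\Theta)}S_vS_w^\Omega=\sum_{u\in W_X(\Theta,\Xi)}S_u .
\]
Distinct elements of $W_X(\Theta,\Xi)$ induce distinct maps $V_\Xi\to V_\Theta$. So we may compare the parts which are $w$-equivariant for $A_\Xi$, and these are $S_w^\Omega$ and $S_w$.
\end{proof}

Consider the points $\sigma$ above $\fm$ with $h(\sigma)=\lambda$. They belong to families of the $X_\Theta$ with $\Theta\subset\Omega$, and each is the twist of a unitary point by $e^{-\lambda}$. By (B) for $X_\Omega^L$ and twisting, $\cF^\Omega$ and the $\sS_w$ with $w\in W_\Omega$ are regular at these points. Put
\[
\cT_\lambda=\Big\{(F_\sigma)\in\bigoplus_{h(\sigma)=\lambda}\widehat\sL_\sigma\ :\ F_{w\sigma}=\sS_wF_\sigma\text{ for }w\in W_\Omega\Big\}.
\]

\begin{proposition}\label{p:tempered}
The map $\cF^\Omega:\hS(X_\Omega)_\lambda\to\cT_\lambda$ is surjective. Its kernel is the sum of the submodules $e_\Xi^\Omega\hS(X_\Xi)_\mu$, taken over all $\Xi\subset\Omega$ and $\mu\in V_\Xi$ such that
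\begin{equation}\label{e:bad}
p_\Omega\mu=\lambda\quad\text{and}\quad\langle\mu-\lambda,H\rangle>0\ \text{ for some }H\in V_\Xi^+ .
\end{equation}
\end{proposition}

\begin{proof}
Everything is induced from $X_\Omega^L$. On an induced representation, $\fz$ acts through a finite homomorphism to the Bernstein center of $L_\Omega$. Thus completion at $\fm$ is the sum of the completions at the points $\fn$ above $\fm$, and the summand of index $\lambda$ comes from those $\fn$ whose central character has real part $-\lambda$. We treat each $\fn$ separately and twist by $e^\lambda$. This reduces us to the case
\[
X=X_\Omega^L,\qquad G=L_\Omega,\qquad\lambda=0,
\]
with $\fm$ having unitary central character. The positive cone for $X_\Omega^L$ in $V_\Xi$ is $V_\Xi^++V_\Omega$, and $\mu-\lambda$ is orthogonal to $V_\Omega$. So \eqref{e:bad} says exactly that $\mu-\lambda$ violates the criterion in (A).

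Let $K\subset\hS(X)$ be the sum in the statement. By (A), the dual of $\hS(X)/K$ is the space of tempered functions killed by a power of $\fm$. It suffices to show that $\cF^*$ maps the dual of $\cT_0$ bijectively onto this space.

Averaging over the scattering operators gives a continuous $\fz$-linear projection from all smooth sections onto the invariant ones. It does the same for formal sections at the unitary points above $\fm$. Hence every finite jet of an element of $\cT_0$ is the jet of an invariant smooth section. By (B), an element of the dual of $\cT_0$ therefore defines a continuous functional on $\sC(X)$, nonzero if the element is nonzero. As $\cS(X)$ is dense in $\sC(X)$, the map $\cF^*$ is injective with values in tempered functions.

Conversely, let $\phi$ be tempered and killed by $\fm^k$. By (B), and by composition with the averaging projection, it defines a distribution on the unitary families which is killed by $\fm^k$. This distribution is supported on the finite set of unitary points above $\fm$. So it factors through a finite jet there, and $\phi$ is in the image of $\cF^*$.
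\end{proof}

\section{Leading terms}\label{s:leading}

\begin{proposition}\label{p:leading}
Let $\lambda\in V_\Omega^{++}$ and $g\in\hS(X_\Omega)_\lambda$. Let $\sigma$ be a point above $\fm$ in any family.
\begin{enumerate}
\item If $|h(\sigma)|<|\lambda|$, the germ of $\cF(e_\Omega g)$ at $\sigma$ is zero.
\item Suppose that $\sigma$ is positive and $|h(\sigma)|=|\lambda|$. Then this germ equals that of $\cF^\Omega g$ if $h(\sigma)=\lambda$, and is zero otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma\in Y_\CC$, where $Y$ is a family of $X_\Theta$. Choose a point above $\sigma$ on the cover in (D); this does not change the completed local ring.

We begin with a general remark. Let $B$ be a rational family of $G$-morphisms $\cS(X_\Omega)\to\sL$, and suppose it is a generalized eigenvector of $A_\Omega$ for a character $\chi$ with values in $\widehat{\mathcal O}_\sigma^\times$. Extend $B$ to $\hS(X_\Omega)$ by linearity over $\widehat\fz$. We claim:
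\begin{equation}\label{e:claim}
\text{$Bg=0$ unless the exponent of $B$ at $\sigma$ has real part $\lambda$.}
\end{equation}
Indeed, if the real part is different, choose $b\in A_\Omega$ such that $|\chi(b)(\sigma)|$ differs from the common absolute value of the eigenvalues of $b$ on $\hS(X_\Omega)_\lambda$ modulo $\fm$. On this module $b$ is killed by a monic polynomial $P\in\widehat\fz[x]$ whose roots modulo $\fm$ are these eigenvalues. Then $P(\chi(b))$ is a unit of $\widehat{\mathcal O}_\sigma$. So $P(x)$ and any power of $x-\chi(b)$ generate the unit ideal of $\widehat{\mathcal O}_\sigma[x]$, which proves \eqref{e:claim}.

Write $\cF_Y(e_\Omega g)=\sum_iB_ig$ as in (D). If $B_ig\ne0$, then \eqref{e:exponents} equals $\lambda$. Pairing with $\lambda$, we obtain
\[
|\lambda|^2=\langle\mu_i,\lambda\rangle+\langle w_ih(\sigma),\lambda\rangle\le\langle\mu_i,\lambda\rangle+|h(\sigma)|\,|\lambda| .
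\]
Since $\lambda\in V_\Omega^{++}$, we have $\langle\mu_i,\lambda\rangle\le0$, with equality only if $\mu_i=0$. This proves (1). It also shows that in case (2) only the $B_i$ with $\mu_i=0$ contribute.

By (D), the sum of those $B_i$ is $\cF_Y\circ\iota_\Omega$. Insert the resolution of the identity on $L^2(X_\Omega)$ from (C), and use $\iota_\Omega\iota_\Xi^\Omega=\iota_\Xi$. This gives
\begin{equation}\label{e:unitarypart}
\sum_{\mu_i=0}B_i=\sum_{\Xi\subset\Omega}c_\Omega(\Xi)^{-1}\sum_{w\in W_X(\Theta,\Xi)}\sS_w\circ\cF^\Omega_\Xi ,
\end{equation}
first on the unitary set, and then as an identity of rational families.

The term of index $w$ is an eigenvector of $A_\Omega$, whose exponent at $\sigma$ has real part $p_\Omega(w^{-1}h(\sigma))$. By \eqref{e:claim} it kills $g$ unless this equals $\lambda$. As $|h(\sigma)|=|\lambda|$, that forces $w^{-1}h(\sigma)=\lambda$. Both $h(\sigma)$ and $\lambda$ lie in $V^+$, so $h(\sigma)=\lambda$, $\Theta\subset\Omega$ and $w\in W_\Omega$.

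There are $c_\Omega(\Theta)$ pairs $(\Xi,w)$ with $w\in W_\Omega$, and $c_\Omega(\Xi)=c_\Omega(\Theta)$ for each of them. By Lemma \ref{l:compatible} and the invariance of $\cF^\Omega g$, each gives $\sS_w\cF_\Xi^\Omega g=\cF_\Theta^\Omega g$. This proves (2).
\end{proof}

\part{Paley--Wiener theorems}

\section{The Schwartz space}\label{s:schwartz}

\subsection{The local filtration}

Fix $\fm$. For $t\ge0$, put
\[
N_t=\sum_{\Omega}\ \sum_{\lambda\in V_\Omega^{++},\ |\lambda|\ge t}e_\Omega\hS(X_\Omega)_\lambda\ \subset\ \hS(X),
\]
and define $N_{>t}$ by the strict inequality. This is a finite decreasing filtration. The terms with $\Omega=\Delta_X$ show that $N_0=\hS(X)$. By Lemma \ref{l:langlands}(1) and transitivity,
\begin{equation}\label{e:retraction}
e_\Xi\hS(X_\Xi)_\mu\subset N_{|\mu^+|}\qquad\text{for all $\Xi$ and all $\mu\in V_\Xi$.}
\end{equation}
Write $\cF_a$ for the collection of the $\cF_Y$ with $a(Y)=a$.

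\begin{proposition}\label{p:local}
Let $a\le|\fm|^2$, and define $t\ge0$ by $a+t^2=|\fm|^2$. Then $\widehat{\cS(X)_a}=N_t$ and $\widehat{\cS(X)_{<a}}=N_{>t}$. For $f\in N_t$, the germs of $\cF_af$ at positive points are regular. They define an isomorphism
\[
N_t/N_{>t}\xrightarrow{\ \sim\ }\bigoplus_{\lambda\in V^+,\ |\lambda|=t}\cT_\lambda ,
\]
whose inverse is induced by the maps $e_\Omega$ through Proposition \ref{p:tempered}.
\end{proposition}

\begin{proof}
By \eqref{e:pythagoras}, the points above $\fm$ in families with $a(Y)=a$ are exactly those with $|h(\sigma)|=t$. Those in families with $a(Y)>a$ have $|h(\sigma)|<t$. So Proposition \ref{p:leading}(1) shows that $\cF_{a'}$ kills $N_t$ for $a'>a$, and that $\cF_a$ kills $N_{>t}$.

The maps $e_\Omega$ give a surjection
\[
e:\bigoplus_{\lambda\in V^+,\ |\lambda|=t}\hS(X_\Omega)_\lambda\longrightarrow N_t/N_{>t}.
\]
By Proposition \ref{p:leading}(2), the composite of $e$ with the germs of $\cF_a$ at positive points is the direct sum of the maps $\cF^\Omega$. By Proposition \ref{p:tempered} this composite has image $\bigoplus\cT_\lambda$, and its kernel is the sum of the $e_\Xi^\Omega\hS(X_\Xi)_\mu$ with $\mu$ as in \eqref{e:bad}. Lemma \ref{l:langlands}(2) and \eqref{e:retraction} show that $e$ kills this kernel. This proves the isomorphism. In particular,
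\begin{equation}\label{e:step}
N_t\cap\ker\cF_a=N_{>t}.
\end{equation}

Completion is exact, so $\widehat{\cS(X)_a}$ is the common kernel in $\hS(X)$ of the $\cF_{a'}$ with $a'>a$. We have seen that it contains $N_t$. For the opposite inclusion, start from $N_0=\hS(X)$ and apply \eqref{e:step} successively at the finitely many jumps $t'<t$ of the filtration. One more application gives $\widehat{\cS(X)_{<a}}=N_{>t}$.
\end{proof}

\begin{theorem}\label{t:graded}
The map $\cF_a$ induces an isomorphism $\cS(X)_a/\cS(X)_{<a}\simeq\Lambda_a(X)$. For $\fm$ and $t$ as above,
\begin{equation}\label{e:Lambdalocal}
\widehat{\Lambda_a(X)}\simeq\bigoplus_{\lambda\in V^+,\ |\lambda|=t}\cT_\lambda ,
\end{equation}
and $\widehat{\Lambda_a(X)}=0$ if $|\fm|^2<a$.
\end{theorem}

\begin{proof}
Every $\mu\in V_\Theta$ is carried into $V^+$ by some $w\in W_X$ with $w\Theta\subset\Delta_X$. So every point of every complexified family is conjugate to a positive point. It follows that the poles of the elements of $\Lambda_a(X)$ are bounded by those of the finitely many operators $\sS_w$. Thus $\Lambda_a(X)$ is finitely generated over $\fz$. By \eqref{e:pythagoras}, its completion vanishes if $|\fm|^2<a$.

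A rational section is regular at a point if its formal germ is. Hence Proposition \ref{p:local}, applied to all $\fm$, gives $\cF_a(\cS(X)_a)\subset\Lambda_a(X)$. The kernel of $\cF_a$ on $\cS(X)_a$ is $\cS(X)_{<a}$ by definition.

Surjectivity can be checked after completion at each $\fm$. An element of $\widehat{\Lambda_a(X)}$ is an invariant collection of germs, so it is determined by its germs at positive points. These are regular and invariant, so they define an element of $\bigoplus\cT_\lambda$. We obtain maps
\[
N_t/N_{>t}\longrightarrow\widehat{\Lambda_a(X)}\lhook\joinrel\longrightarrow\bigoplus_{|\lambda|=t}\cT_\lambda .
\]
Their composite is bijective by Proposition \ref{p:local}. Hence both are bijective.
\end{proof}

\subsection{Proof of Theorem \ref{t:B}}\label{ss:proofB}

By the principal part of a rational section along $D$ we mean its class modulo the sections that are regular at the generic point of $D$. Let $a=a(Y)$, and let $\cF_{>a}$ be the collection of the $\cF_{Y'}$ with $a(Y')>a$. Its kernel is $\cS(X)_a$. For $f$ in this kernel, $\cF_Yf$ is regular at a point of $D$ by Theorem \ref{t:graded}, hence along $D$. So the principal part of $\cF_Yf$ factors through a $\fz$-linear map $r_D$ on $\cF_{>a}(\cS(X))$.

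The image of $\cF_Y$ has a common denominator, so $r_D=0$ for almost all $D$. The image of $r_D$ is killed by a power of the ideal $\fp\subset\fz$ of elements vanishing on $D$. Embed $\cF_{>a}(\cS(X))$ in the module $R$ of all sections with a suitable fixed denominator. By the Artin--Rees lemma, $r_D$ kills the elements which lie in $\fp^nR$, for large $n$. This is the assertion about jets.

The conditions \eqref{e:residue} are necessary by construction. Let $F$ be an invariant collection satisfying them. Suppose, by descending induction on $a$, that $F_{Y'}=\cF_{Y'}f$ for some $f\in\cS(X)$ and all $Y'$ with $a(Y')>a$. For $a(Y)=a$, condition \eqref{e:residue} says that $F_Y-\cF_Yf$ has no pole along any divisor through a positive point. As $Y_\CC$ is smooth, it is regular at all positive points. So these differences form an element of $\Lambda_a(X)$, which by Theorem \ref{t:graded} is $\cF_af'$ for some $f'\in\cS(X)_a$. Replacing $f$ by $f+f'$ completes the induction. \qed

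\subsection{Proof of Theorem \ref{t:C}}\label{ss:eigen}

The \emph{growth rate} of $\phi\in\cA(X)$ is the maximum of $|\mu^+|$, where $\mu$ runs over the real parts of the exponents of all the $e_\Xi^*\phi$. Note that $|\mu^+|$ is the maximum of $\langle\mu,H\rangle$ over $H\in V_\Xi^+$ with $|H|\le1$. For $\lambda\in V_\Omega^{++}$, the \emph{leading term} of index $\lambda$ is the component of $e_\Omega^*\phi$ whose exponents have real part $\lambda$.

It suffices to treat functions killed by a power of one ideal $\fm$. Among these, by \eqref{e:retraction}, $\cA(X)_{\le t}$ is the annihilator of $N_{>t}$ and $\cA(X)_{<t}$ is the annihilator of $N_t$. The proof of Proposition \ref{p:tempered} identifies the dual of $\cT_\lambda$ with the corresponding part of $\cA_\lambda$. So the theorem is the Matlis dual of the isomorphism in Proposition \ref{p:local}. \qed

\section{Invariant distributions}\label{s:distributions}

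Let now $X$ and $X'$ be tempered symmetric spaces of $G$. Objects attached to $X'$ carry a prime. The ring $\fz$ acts on $\cI$ through the first factor. Completion at $\fm$ on that factor corresponds to completion on the second at the contragredient point, which has the same length. The space of all coinvariants is the union of its direct summands of level $J$, so we keep working at this level.

\subsection{Standard modules}\label{ss:standard}

Let $Q$ be a parabolic subgroup with Levi subgroup $L$, and let $\nu\in\mathfrak a_L^*$ be strictly positive for $Q$. By a \emph{standard module of type $(Q,\nu)$} we mean $I_Q(\tau)$, where $\tau$ has finite length and $\tau\otimes e^{-\nu}$ is tempered. We use two facts from the Langlands classification (\cite[Ch.~XI]{BW}, \cite[Ch.~VII]{Re}).
\begin{itemize}
\item If $\tau$ is irreducible, $I_Q(\tau)$ has a unique irreducible quotient. It is the unique irreducible submodule of $I_{Q^-}(\tau)$. All other constituents have Langlands parameters shorter than $\nu$.
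\item The part of the Jacquet module of $I_Q(\tau)$ along $Q^-$ whose central exponents have real part $\nu$ is $\tau$.
\end{itemize}
Consider standard modules of types $(Q,\nu)$ and $(Q',\nu')$. The dual of their tensor product over $G$ is $\Hom_G(I_Q\tau,I_{Q'}\tilde\tau')$. The first fact, applied on both sides after reducing to irreducible $\tau$ and $\tau'$, shows that
\begin{equation}\label{e:orth}
I_Q\tau\otimes_GI_{Q'}\tau'=0\quad\text{unless $(Q',\nu')$ is conjugate to $(Q^-,-\nu)$.}
\end{equation}
In the remaining case, the second fact and Frobenius reciprocity give
\begin{equation}\label{e:orth2}
I_Q\tau\otimes_GI_{Q^-}\tau'=\tau\otimes_L\tau' .
\end{equation}

Since $X$ is tempered, the representation induced from a unitary member $\sigma$ of any family is tempered, and hence so is $\sigma$. Since $X$ is symmetric, $V_\Omega^{++}$ is the intersection of $V_\Omega$ with the open positive chamber of the parabolic $P_\Omega$ opposite to $P_\Omega^-$. (To check the sign: the constant function on $X_\Omega$ grows, and its exponent is $\delta_{P_\Omega}^{1/2}$.) Now
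\[
\cT_\lambda=I_{\Omega^-}(\cT_\lambda^L),
\]
where $\cT_\lambda^L$ is the analogous module for $X_\Omega^L$. The constituents of $\cT_\lambda^L$ are twists by $e^{-\lambda}$ of tempered representations. Thus each quotient $\cT_\lambda/\fm^k\cT_\lambda$ is a standard module of type $(P_\Omega^-,-\lambda)$.

Put $D_a=\Lambda_a(X)\otimes_G\Lambda_a(X')$.

\begin{lemma}\label{l:primes}
For $a\ne a'$ we have $\Lambda_a(X)\otimes_G\Lambda_{a'}(X')=0$. The support of any nonzero element of $D_a$ contains a maximal ideal $\fm$ with $|\fm|^2=a$.
\end{lemma}

\begin{proof}
Complete at any $\fm$, and apply \eqref{e:Lambdalocal} and \eqref{e:orth} modulo the powers of $\fm$. If $a\ne a'$, the parameters $\lambda$ on the two sides have different lengths. This proves the first claim.

For $a=a'$, we similarly obtain from \eqref{e:orth2} that
\begin{equation}\label{e:Dlocal}
\widehat D_a\simeq\bigoplus_{(\lambda,\lambda')}\cT^L_\lambda\otimes_{L}\cT'^{L}_{\lambda'} .
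\end{equation}
Here $|\lambda|^2=|\fm|^2-a$, and the sum is over the pairs for which $(P'_{\Omega'},\lambda')$ is conjugate to $(P_\Omega^-,-\lambda)$. In each summand we have conjugated so that $L_\Omega=L'_{\Omega'}=L$ and $\lambda'=-\lambda$.

Fix such a pair, and put
\[
E=\Lambda_a(X_\Omega^L)\otimes_L\Lambda_a(X'^L_{\Omega'}).
\]
This is a finitely generated module over the factor $\fz_L$ of the Bernstein center of $L$ which lies over $\fz$. Apply \eqref{e:Lambdalocal} to the Levi varieties. It shows that the summand of \eqref{e:Dlocal} is a sum of completions of $E$, at points $\fn$ above $\fm$ whose central character has real part $-\lambda$. For $s\in\CC$, multiply functions on the first Levi variety by $e^{s\lambda}$, and those on the second by $e^{-s\lambda}$. This defines an action of $\CC$ on $E$, compatible with its action on $\fz_L$ by twisting. A divisible group acts trivially on a finite set. So each associated prime of $E$ is invariant under these twists.

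The support of a nonzero element of $D_a$ contains the zero set of an associated prime $\fp$ of $D_a$. Choose $\fm\supset\fp$. Associated primes are compatible with completion and with restriction of scalars. Hence, by \eqref{e:Dlocal}, $\fp$ is the contraction of an associated prime $\mathfrak q$ of one of the modules $E$, with $\mathfrak q$ contained in a point $\fn$ as above. The twist of $\fn$ by $e^\lambda$ still contains $\mathfrak q$. Its squared length is $|\fm|^2-|\lambda|^2=a$. Its contraction to $\fz$ is the required maximal ideal.
\end{proof}

\subsection{Proof of Theorem \ref{t:D}}\label{ss:proofD}

By Theorem \ref{t:graded}, Lemma \ref{l:primes} and right exactness, $\cS(X)_{<a}\otimes_G\Lambda_a(X')=0$. Hence the image of $\cS(X)_{<a}\otimes\cS(X')_a$ in $\cI$ is $\cI_{<a}$. The same holds with the two factors exchanged. We therefore have a surjection
\[
q_a:D_a\longrightarrow\cI_a/\cI_{<a}.
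\]

Let $|\fm|^2=a$. By \eqref{e:pythagoras}, no family with $a(Y)>a$ has a point above $\fm$. So $\widehat{\cS(X)_a}=\hS(X)$, and similarly for $X'$. By right exactness again,
\begin{equation}\label{e:top}
\widehat\cI_a=\widehat\cI,\qquad\widehat\cI/\widehat\cI_{<a}=\widehat D_a=\cT_0\otimes_G\cT_0' .
\end{equation}
Thus $q_a$ is bijective after completion at every such $\fm$. By Lemma \ref{l:primes}, its kernel is zero. This proves (1).

For (2) we must show that a nonzero $u\in\cI$ is not killed by all tempered relative characters. Choose $a$ such that $u\in\cI_a$ and $u\notin\cI_{<a}$. By (1) and Lemma \ref{l:primes}, the image of $u$ in $\widehat D_a$ is nonzero for some $\fm$ with $|\fm|^2=a$. By \eqref{e:top}, there are then an integer $k$ and an invariant pairing between $\pi=\cT_0/\fm^k\cT_0$ and $\cT_0'$ which does not kill $u$.

The representation $\pi$ is tempered of finite length. The pairing defines a morphism $\cT_0'\to\tilde\pi$, which factors through a finite jet. The resulting maps $\cS(X)\to\pi$ and $\cS(X')\to\tilde\pi$ take finite jets of the Fourier transform at unitary points. By (B), they extend continuously to the Harish-Chandra Schwartz spaces. So the pairing is a tempered relative character. \qed

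\section{Examples}

\subsection{Functions on the tree, and the role of factorizability}\label{ss:tree}

Let $T\subset\PGL_2$ be the split torus, $K$ a maximal compact subgroup fixing a vertex of the tree, and $q$ the cardinality of the residue field. Consider a function on the vertices which transforms under $T$ by the unramified character with parameter $\omega$, and has eigenvalue $q^{1/2}(z+z^{-1})$ for the adjacency operator. Let $\phi(n)$ be its value at distance $n$ from the apartment of $T$, above a fixed vertex, with $\phi(0)=1$. Then
\begin{align*}
(\omega+\omega^{-1})\phi(0)+(q-1)\phi(1)&=q^{1/2}(z+z^{-1})\phi(0),\\
\phi(n-1)+q\phi(n+1)&=q^{1/2}(z+z^{-1})\phi(n)\qquad(n\ge1).
\end{align*}
The solution is $\phi(n)=q^{-n/2}\big(c(z)z^n+c(z^{-1})z^{-n}\big)$, with
\[
c(z)=\frac{(1-q^{-1/2}\omega z^{-1})(1-q^{-1/2}\omega^{-1}z^{-1})}{(1-q^{-1})(1-z^{-2})}.
\]
The normalized Eisenstein integral is $\phi/c(z)$, and the positive points are those with $|z|\ge1$. For unitary $\omega$ the function $c$ has no zero there, so no discrete series has a $K$-fixed vector.

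Take first the symmetric space $X=T\backslash\PGL_2$, so that $\omega=1$. The transforms of $K$-invariant test functions are the quotients $P(z)/c(z)$, where $P$ is a Laurent polynomial symmetric in $z$ and $z^{-1}$. The invariant rational sections are the $P/c$ with $P$ rational and symmetric. Such a section is regular on $|z|\ge1$ exactly when $P$ is a Laurent polynomial, in agreement with Theorem \ref{t:A}.

Now take $X=\PGL_2$ with the action of $T\times\PGL_2$. This spherical variety is not factorizable, and $\omega$ becomes a spectral variable. The transform of the basic function is a constant multiple of $1/c$, and its discrete components vanish. It has poles along $z=q^{-1/2}\omega^{\pm1}$, and these divisors meet the region $|z|\ge1$. So Theorem \ref{t:A} fails for this variety.

\subsection{The group case}

Let $X=H$ be a reductive group and $G=H\times H$. The subspaces $\cS(H)_a$ are two-sided ideals of the Hecke algebra. The scattering operators are given by standard intertwining operators \cite[\S15]{DHS}, so Theorem \ref{t:A} describes the successive quotients of these ideals in classical terms. Theorem \ref{t:B} is then a Paley--Wiener theorem on the tempered dual of $H$. It differs from that of Bernstein and Heiermann, which is stated on representations induced from cuspidal ones, and unlike theirs it holds in the same form for every symmetric space.

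\end{document}
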